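# An h-principle for characteristic gluing, and vacuum collapse to every Kerr black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two spheres in vacuum spacetimes can be glued along a null hypersurface, to any finite order, whenever their first-order data can be interpolated with positive tangential Ricci tensor. No smallness or symmetry is assumed. We deduce that a sphere of positive outgoing expansion can be glued to a Kerr event horizon, $|a|\le M$, if and only if its area is less than that of the horizon. We prove the gluing conjecture of Kehle and Unger for all spins, for target spheres in the globally hyperbolic part of Kerr. Consequently every Kerr black hole forms in finite time in vacuum collapse.

## 1. Introduction

### 1.1 Previous results

Characteristic gluing joins a sphere in one vacuum spacetime to a sphere in another along a null hypersurface. Kehle and Unger asked which pairs of spheres can be glued [KU2, Question 1]. They conjectured that a Schwarzschild symmetry sphere of mass $M_i$ and radius $R_i$ can be glued to any non-antitrapped Kerr coordinate sphere with $R_f\gg R_i$, $M_f\gg M_i$ and $0\le|a_f|\le M_f$ [KU2, Conjecture 1]. They also asked for a mechanism that can spin a black hole both up and down.

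The following is known.

* **Small data.** Aretakis, Czimek and Rodnianski [ACR] proved $C^2$ gluing near Minkowski space modulo ten charges. Czimek and Rodnianski [CR] removed this obstruction under a positivity condition. Sansom [Sa] proved $C^3$ gluing modulo twenty charges. Chruściel, Cong and Gray [CCG] treated $C^k$ gluing near static backgrounds.
* **Slow rotation.** Kehle and Unger [KU2] glued Minkowski space, to order $C^2$, to Kerr horizons with $|a|\ll M$. This followed their disproof of the third law with charged matter [KU1].
* **Extremal rotation.** Czimek [Cz] glued any exterior Kerr coordinate sphere, to order $C^2$, to an extremal horizon of sufficiently large mass, and so disproved the third law in vacuum. His method uses the degeneracy of the horizon and does not treat $|a|<M$.

We treat all spins and all finite orders, allow arbitrary expanding initial spheres, and replace "sufficiently large mass" by the sharp condition.

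### 1.2 Results

Near a null hypersurface $\mathcal N=\{r=0\}\cong I\times S^2$, use Gaussian null coordinates
$$g=2\,dv\,dr+f\,dv^2+2b_A\,dv\,dx^A+\gamma_{AB}\,dx^Adx^B,\qquad f=-2\kappa r+O(r^2),\quad b=rh+O(r^2).$$
The future generator is $L=\partial_v$, and a prime denotes $\partial_v$. On $\mathcal N$ put
$$\chi=\tfrac12\gamma',\quad \theta=\operatorname{tr}\chi,\quad Y=\tfrac12\partial_r\gamma,\quad y=\operatorname{tr}Y,\quad E(\gamma,h)=\operatorname{Ric}(\gamma)+\operatorname{sym}\nabla h-\tfrac12h\otimes h .$$
The outgoing and ingoing expansions are $\theta$ and $-y$. The pullback $\mathcal R$ of $\operatorname{Ric}(g)$ to $\mathcal N$ is given by the standard formulas (cf. [MI])
$$\begin{aligned}
\mathcal R_{vv}&=\kappa\theta-\theta'-|\chi|^2,\\
\mathcal R_{vA}&=\big(-\tfrac12(h'+\theta h)+\operatorname{div}\chi-\nabla\theta-\nabla\kappa\big)_A,\\
\mathcal R_{AB}&=\big(E-2Y'-2\kappa Y+2(\chi Y+Y\chi)-\theta Y-y\chi\big)_{AB}.
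\end{aligned}\tag{1}$$

The *first-order state* of a sphere is $(\gamma,\theta,h,Y)$. The boost $L\mapsto e^uL$ changes it to $(\gamma,e^u\theta,h-2du,e^{-u}Y)$.

**Definition.** A *strict subsolution* is a smooth tuple $(\gamma,h,Y,\kappa)$ on $[v_0,v_1]\times S^2$ for which (1) is a positive definite quadratic form on $T\mathcal N$.

We say that $S_0$ can be *glued to $S_1$ to order $k$* if the vacuum equations for the $k$-jet of $g$ along $\mathcal N$ (§2) have a solution with the following property. Near its two ends, it agrees with the jets of the given spacetimes along the outgoing null hypersurfaces through $S_0$ and $S_1$, suitably foliated. Our solutions are smooth in $v$ and of class $H^s$ in the angles, with $s$ as large as desired.

**Theorem 1.** Let $S_0,S_1$ be spacelike spheres in smooth vacuum spacetimes. Suppose that, for some parametrizations and normalizations of $L$, their first-order states are joined by a strict subsolution. Then $S_0$ can be glued to $S_1$ to every finite order. If $y>0$ along the subsolution, then $y>0$ along the gluing.

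The criterion is sharp up to taking closures. Given a smooth vacuum gluing, solve (1) with a small positive right side (§2). This gives strict subsolutions from $S_0$ that end arbitrarily near the state of $S_1$.

Write $r_\pm=M\pm\sqrt{M^2-a^2}$, and let $A(M,a)=8\pi Mr_+$ be the horizon area.

**Theorem 2.** Let $M>0$, $|a|\le M$ and $k\ge1$. Let $S_0$ be a sphere with $\theta>0$ in a smooth vacuum spacetime, and let $S_1$ be a cut of the future event horizon of Kerr$(M,a)$. Then $S_0$ can be glued to $S_1$ to order $k$ if and only if
$$|S_0|<A(M,a).$$
One can keep $y>0$ if $S_1$ is a coordinate sphere and $S_0$ is a symmetry sphere of Minkowski space or of a Schwarzschild exterior, or a coordinate sphere just outside a subextremal horizon.

**Theorem 3.** There is a universal constant $C$ with the following property. Let $R_i>2M_i\ge0$, $M_f>0$, $M_f\ge2M_i$, $|a_f|\le M_f$ and $R_f\ge CR_i$. Assume $R_f>r_-$ or $R_f=r_+$. Then the Schwarzschild sphere $(M_i,R_i)$ can be glued, to every finite order, to the ingoing Kerr coordinate sphere of radius $R_f$ in Kerr$(M_f,a_f)$.

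This is [KU2, Conjecture 1] for targets in the exterior, on the event horizon, or in the interior before the Cauchy horizon. The hypothesis $R_i>2M_i$ is forced by Raychaudhuri's equation. We do not treat the remaining spheres, with $R_f\le r_-$, and we do not claim $C^\infty$ gluing.

**Corollary 4.** Let $M_j>0$ and $|a_j|\le M_j$ for $1\le j\le n$, with $A(M_1,a_1)<\dots<A(M_n,a_n)$. For every $m$ there is a $C^m$ vacuum spacetime with an asymptotically flat Cauchy surface $\Sigma\cong\mathbb R^3$ such that:

1. $\Sigma\subset J^-(\mathscr I^+)$;
2. the spacetime contains, in succession, an exact slab of the horizon of Kerr$(M_j,a_j)$ with an exterior collar, for each $j<n$;
3. after a finite advanced time, the exterior and the event horizon are exactly those of Kerr$(M_n,a_n)$.

Thus every Kerr black hole forms in vacuum collapse. A Schwarzschild horizon of mass $M$ can be followed by an extremal one of any mass greater than $\sqrt2M$, which is Christodoulou's reversible limit [Ch]. An extremal horizon can also be spun down to Schwarzschild.

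### 1.3 Method

The exact gluing step resembles the scheme of Fang, Szeftel and Touati [FST]. They reduce the spacelike constraints to a Fredholm problem and remove its cokernel with compactly supported correctors. They use a freedom in the problem, the boundary condition, to ensure that no conservation law obstructs the correctors. Here the freedom is the background shear. We choose it once to make the linearized problem have finite-dimensional cokernel (§5), and once to make correctors act on every transversal derivative (§4).

The first-order correctors (§3) combine Nash's decomposition of a positive form [Na] with the effective stress tensor of high-frequency waves [Is]; see also [LR, CR]. Linearizing about an auxiliary trajectory is Coron's return method [Co].

## 2. The null constraints

Put $\gamma^{(j)}=\partial_r^j\gamma|_{r=0}$. We recall the standard structure of the vacuum equations along $\mathcal N$ [MI, Re].

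* The equation $R_{rr}=0$ determines $\operatorname{tr}\gamma^{(j)}$, for $j\ge2$, algebraically from lower orders.
* The equations $R_{rA}=R_{rv}=0$ determine the higher Taylor coefficients of $b$ and $f$.
* After substituting these, $\partial_r^{j-1}R_{AB}=0$ becomes
$$(\gamma^{(j)})'=\mathcal A_j\gamma^{(j)}+\mathcal B_j.\tag{2}$$
 Here $\mathcal A_j$ is polynomial in $\gamma^{\pm1},\chi,\kappa$. The term $\mathcal B_j$ is polynomial in these, in $h,\gamma^{(1)},\dots,\gamma^{(j-1)}$, and in their angular derivatives.
* The Bianchi identity propagates $R_{rr}=0$ from one cut, and $R_{vv}=R_{vA}=0$ from $r=0$.

Assign *weight* $0$ to $\gamma,\chi,\kappa$, weight $1$ to $h$ and $\partial_A$, and weight $2j$ to $\gamma^{(j)}$. The scaling $(v,r,x)\mapsto(v,\ell^2r,\ell x)$, $g\mapsto\ell^{-2}g$ preserves the gauge and the equations. Hence every term of (2) has weight $2j$.

Write $\gamma=\Phi^2c$, where $c$ has a fixed area form. We call $(c(v),\kappa(v))$ the *control*. A *state* consists of $\gamma,\theta,h,Y$ and the tracefree parts of $\gamma^{(2)},\dots,\gamma^{(k)}$.

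Given a control and a symmetric tensor $T$ on $\mathcal N$, the system $\mathcal R=T$ consists of
$$\Phi''=\kappa\Phi'-\big(\tfrac18|c'|_c^2+\tfrac12T_{vv}\big)\Phi,$$
followed by a linear ODE for $h$ and a linear ODE for $Y$. It can be solved in either direction as long as $\Phi>0$. For $T=0$ we then solve (2), and call the result an *arc*. An arc is *resting* if $c'=0$ and $\kappa=0$ near both ends. Resting arcs with matching end states concatenate smoothly.

We use two elementary facts.

**(C) Continuity.** Suppose that $c_n\to c$ in $H^1_vC^m_x$ and $(\kappa_n,T_n)\to(\kappa,T)$ in $L^1_vC^m_x$, for all $m$. Then the first-order states with given initial value converge in $C^0_vC^m_x$, for all $m$. This follows from Grönwall's inequality, applied to the three equations in turn.

**(O) Openness.** A strict subsolution can be perturbed to join any nearby pair of first-order states, continuously in that pair. It suffices to add to $(\gamma,h,Y)$ small tensors that are polynomial in $v$.

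Below, a *family* is a continuous map from a compact ball of parameters $t$ into smooth objects. Estimates are uniform in $t$. "Close" refers to an arbitrary prescribed $C^m(S^2)$ norm unless stated otherwise.

## 3. First-order correctors

Let $K_i$ be finitely many compact subsets of the interior of $I\times S^2$, each lying over a chart. Consider phases
$$\Theta_i=\lambda\omega_iv+\lambda^P l_i(x).$$
Here $P\in\mathbb N$, the $l_i$ are linear in the chart coordinates, and the $\omega_i$ are rationally independent.

A *profile* is a finite sum $u=\sum_nu_n(v,x)e^{in\cdot\Theta}$ with smooth coefficients, such that $\operatorname{supp}u_n\subset K_i$ whenever $n_i\ne0$. Its mean is $\langle u\rangle=u_0$. A function of $(v,x,\lambda)$ *has an expansion* if, in every $C^m$ norm, it is approximated to any order in $\lambda^{-1}$ by truncations of a series $\sum_{p\ge p_0}\lambda^{-p}u^{[p]}$ of profiles. The expansion is *bounded* if $p_0=0$.

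**Lemma 5.** Let $u'=\mathcal Au+\mathcal B$, with initial value independent of $\lambda$. Suppose $\mathcal A$ has a bounded expansion and $\mathcal B$ has an expansion. Then $u$ has an expansion, given by the unique formal solution. At the final value of $v$ only the means remain.

*Proof.* On profiles, $\partial_v$ acts as $\partial_v+\lambda\,\omega\cdot\partial_\Theta$. The operator $\omega\cdot\partial_\Theta$ is invertible on profiles of mean zero and preserves the support condition. The oscillating part of the equation at order $\lambda^{1-p}$ therefore determines the oscillating part of $u^{[p]}$. The mean of the equation at order $\lambda^{-p}$ is then a linear ODE for $\langle u^{[p]}\rangle$.

A truncated series solves the equation up to any desired power of $\lambda^{-1}$. Since $\mathcal A$ is uniformly bounded, Grönwall's inequality controls the error, and each derivative costs a fixed power of $\lambda$. The last assertion follows from the support condition. ∎

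**Proposition 6.** Consider a family of strict subsolutions, and a family of states extending their initial first-order states. There is a family of resting arcs from these states whose final first-order states are arbitrarily close to those of the subsolutions, with exactly the same $c$. The function $y$ is uniformly close to that of the subsolutions.

*Proof.* **Decomposition.** Let $T=\mathcal R>0$. At each point $(v,x,t)$, the form $T$ is a positive combination of six squares $(dv+p_i)^2$ that form a basis of the symmetric tensors. We may take the $p_i$ to be nonzero angular covectors, constant in a chart. The coefficients stay positive nearby. A partition of unity by squares gives a finite decomposition
$$T=\sum_i a_i^2(dv+p_i)^2$$
with smooth $a_i$ supported over charts.

Cut off $a_i$ and $\kappa$ near the two ends, and reparametrize $c(v)$ to be constant there. By (C), the solution of $\mathcal R=T$ changes arbitrarily little.

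**Oscillation.** Take a $\gamma$-orthonormal coframe with $e^1=p_i/|p_i|$. Let $\mathsf e_i$ be the endomorphism exchanging the two frame vectors. Put $\Theta_i=\lambda\omega_i(v+p_i\cdot x)$, and solve the vacuum equations with the same $\kappa$ and with
$$c_\lambda=c\,\exp\Big(\sum_i\frac{2a_i}{\lambda\omega_i}\sin\Theta_i\;\mathsf e_i\Big).$$
Lemma 5 applies to each equation in turn. A tilde will denote the oscillating part at order $\lambda^0$.

The pair $(\Phi,\Phi')$ has a bounded expansion with no oscillation at leading order. Hence $\tilde\gamma=0$ and $\tilde\theta=0$. Products of different phases have mean zero, so we may compute with one phase at a time.

Write $w=a\cos\Theta$. Then $\tilde\chi=w\,\mathsf e$. The only oscillating component of the Christoffel symbols of $\gamma$ is $\tilde\Gamma^2_{11}=2|p|w$. The terms of order $\lambda$ in (1) have mean zero. So $h$ and $Y$ have bounded expansions, and these terms give
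$$\tilde h=2|p|w\,e^2,\qquad \tilde Y=\tfrac12|p|^2w\,\mathsf e,\qquad\tilde y=0 .$$

Now take the mean of (1) at order $\lambda^0$. Write $\operatorname{Ric}(\gamma)$ as $\partial\Gamma+\Gamma\Gamma$, and use that the mean commutes with derivatives. We obtain $\mathcal R$ of the leading means, plus the following quadratic terms.

* In $\mathcal R_{vv}$: $\ -\langle|\tilde\chi|^2\rangle=-a^2$.
* In $\mathcal R_{vA}$: $\ -\langle\tilde\Gamma^C_{AB}\tilde\chi^B_C\rangle=-a^2p_A$.
* In $\mathcal R_{AB}$, the $\tilde\Gamma\tilde\Gamma$ terms vanish. The remaining terms are
$$\big\langle-\tilde\Gamma^C\tilde h_C-\tfrac12\tilde h\otimes\tilde h+2(\tilde\chi\tilde Y+\tilde Y\tilde\chi)\big\rangle=|p|^2\langle w^2\rangle\big(-4(e^1)^2-2(e^2)^2+2\gamma\big)=-a^2p\otimes p .$$

The leading means therefore solve $\mathcal R=T$, and by uniqueness they equal the given solution. Lemma 5 gives convergence of the final first-order states in $C^\infty(S^2)$. Since $\tilde y=0$, the function $y$ converges uniformly. ∎

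The higher components of the final state are uncontrolled at this point. The next section resets them.

## 4. Higher transversal derivatives

**Proposition 7.** Let $2\le j\le k$. Consider a family of states with common conformal metric $c_0$, and a family $q$ of symmetric tracefree tensors. There is a family of resting arcs from these states, ending with conformal metric $c_0$, such that:

* $\gamma^{(j)}$ changes by an amount arbitrarily close to $q$;
* the lower components of the state change arbitrarily little;
* $y$ stays uniformly close to its initial value.

*Proof.* **Step 1: reduction.** Use a partition of unity by squares, isothermal coordinates and their rotations by $45^\circ$, and the identity $u=(C+u)-C$ with $C$ large. This writes $q$ as a finite sum of terms
$$\pm\sigma(x)^2\big((dx^1)^2-(dx^2)^2\big),$$
with $\sigma$ smooth and supported in an isothermal chart. It suffices to treat one term. We take $\kappa=0$.

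**Step 2: the background.** On $[-\ell,\ell]$ let $\delta(v)=K\ell^{j-1}F(v/\ell)$. Here $F\in C_c^\infty(-1,1)$ equals $s^{j-1}/(j-1)!$ near $s=0$. Using an angular cutoff, choose the control so that near $\operatorname{supp}\sigma$
$$\gamma=\alpha^2(dx^1)^2+\beta^2(dx^2)^2,\qquad\alpha=\Phi e^{-\delta},\quad\beta=\Phi e^{\delta},\quad\Phi''=-\delta'^2\Phi .$$
We have absorbed the isothermal factor into $\Phi$. For fixed $K$, the state changes by $O(\ell)$ along this arc. Put
$$D=2\alpha^2\partial_v,\qquad Q=D^{j-2}\big(\Phi^{-1}D\log\beta\big).$$

At $v=0$, the derivatives of $\delta$ of order less than $j-1$ vanish. So do the derivatives of $\Phi$ of orders $2,\dots,j-1$. Hence
$$Q(0,x)=(2\Phi^2)^{j-1}\Phi^{-1}K+(\text{a function of }\Phi,\Phi').$$
Choose $|K|$ large and then $\ell$ small. Then $Q$ has whichever sign we wish, near $\{0\}\times\operatorname{supp}\sigma$.

**Step 3: the wave.** Let $\mathsf e$ exchange the unit vectors along $x^1$ and $x^2$. Multiply the control by
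$$\exp\big(\varepsilon\lambda^{-1}a(v,x)\cos\Theta\;\mathsf e\big),\qquad\Theta=\lambda v+\xi x^1,$$
where $a$ is supported in the region in which $Q$ has the chosen sign.

First treat $\varepsilon,\lambda^{-1},\xi$ as independent. The formal solution of (1) and (2) is a power series in $\varepsilon$ and $\lambda^{-1}$. For a component of weight $w$, its coefficients are polynomials in $\xi$ of degree at most $w$. The terms linear in $\varepsilon$ contain only $e^{\pm i\Theta}$, so they vanish at the end of the interval.

*Claim.* At the end of the interval, the coefficient of $\varepsilon^2\xi^{2j}$ in $\gamma^{(j)}$ is
$$\Big((-1)^{j+1}\lambda^{-2j}\int\rho\,Q\,a^2\,dv+O(\lambda^{-2j-1})\Big)\big((dx^1)^2-(dx^2)^2\big),\tag{3}$$
where $\rho>0$ is smooth and depends only on the background.

Assume the claim, and set $\xi=\lambda^{2j+1}$ and $\varepsilon=\lambda^{-2j^2}$. Then $\varepsilon^2\xi^{2j}=\lambda^{2j}$. By Lemma 5, the formal series is now an expansion of the true solution. All other changes in the final state, up to order $j$, are
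$$O(\varepsilon^2\xi^{2j-1}+\varepsilon^3\xi^{2j})=O(\lambda^{-1})\quad\text{in }C^\infty(S^2).$$
With a bump function $\varphi$ supported near $v=0$, take
$$a=\sigma(x)\varphi(v)\Big|\int\rho Q\varphi^2dv\Big|^{-1/2}.$$
Then (3) gives the required change of $\gamma^{(j)}$.

The coefficient of $\varepsilon\xi^2$ in $y$ vanishes by the reflection symmetry in Step 4. So the wave changes $y$ by $O(\varepsilon\xi)$ uniformly, which tends to zero.

**Step 4: proof of the claim.** A term whose degree in $\xi$ equals its weight contains no background quantity of positive weight and no angular derivative of an amplitude. These top-degree terms therefore solve the vacuum equations in a model where $x$ is a parameter, $\partial_1=\partial_\Theta$ and $\partial_2=0$. The background of the model is the plane wave
$$2\,dv\,dr+\alpha(v)^2(dx^1)^2+\beta(v)^2(dx^2)^2.$$
The following computation takes place in formal series in $r,\varepsilon,\lambda^{-1}$.

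Write the model metric as $g_3+\boldsymbol\beta^2(dx^2+\mathsf A)^2$, and put $\boldsymbol\alpha^2=(g_3)_{11}$. The reflection $x^2\mapsto-x^2$ reverses $\varepsilon$. So $\mathsf A$ is odd in $\varepsilon$, and $\hat g=g_3+\boldsymbol\beta^2(dx^2)^2$ is even.

In Kaluza–Klein form, the vacuum equations say that $\boldsymbol\beta^3*_3d\mathsf A=d\psi$ is closed and that
$$\operatorname{div}_3(\boldsymbol\beta^{-3}d\psi)=0,\qquad
\operatorname{Ric}(\hat g)=\tfrac12\boldsymbol\beta^{-4}\big(d\psi^2-|d\psi|^2g_3+|d\psi|^2\boldsymbol\beta^2(dx^2)^2\big).\tag{4}$$
We need only the coefficient of $\varepsilon$ in $\psi$, which we again call $\psi$. It exists because $\partial_1$ is invertible on first harmonics.

Put $m=\alpha\beta^{-3}$, $W=m^{1/2}\psi$ and $W_i=\partial_r^iW$. The first equation of (4) is
$$2m\psi_r'+m'\psi_r=m\alpha^{-2}\psi,\qquad\text{that is,}\qquad DW_{i+1}=W_i .$$
The means $e_i=\langle W_i^2\rangle$ consequently satisfy
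$$\partial_re_i=De_{i+1},\qquad\langle WW_1\rangle=\tfrac12De_1,\qquad\langle2W_1DW+W^2\rangle=D^2e_1-e_0.\tag{5}$$

At $r=0$ we have $\mathsf A_v=0$. The coefficient of $\varepsilon$ in $\mathsf A_1$ is $(\alpha/\beta)\lambda^{-1}a\cos\Theta$, and its $v$-derivative is $\pm m\psi'$. Hence $W=\pm\Phi\lambda^{-1}a\cos\Theta+O(\lambda^{-2})$, and
$$e_i|_{r=0}=\tfrac12\Phi^2(2\alpha^2)^{-2i}a^2\lambda^{-2i-2}+O(\lambda^{-2i-3}).\tag{6}$$
Every coefficient of $e_i$ is compactly supported in $v$.

Let $d$ and $s$ be the means of the $\varepsilon^2$ coefficients of $\log(\boldsymbol\alpha/\boldsymbol\beta)$ and $\log(\boldsymbol\alpha\boldsymbol\beta)$. For a doubly warped metric independent of $x^1,x^2$, the Ricci curvatures in these two unit directions are $-\Box\log\boldsymbol\alpha$ and $-\Box\log\boldsymbol\beta$. The mean of $g_{v1}$ does not enter these or $R_{rr}$ at linear order, by reflection in $x^1$. So the mean of (4) at order $\varepsilon^2$ gives
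$$2\Phi^{-1}(\Phi d_r)'+\big(\log\tfrac\alpha\beta\big)'s_r=\beta^{-4}\big\langle2\psi'\psi_r+\tfrac12\alpha^{-2}\psi^2\big\rangle,\qquad s_{rr}=-\tfrac12\beta^{-4}\langle\psi_r^2\rangle .$$
By (5), these equations become
$$2D(\Phi d_r)=\Phi^{-1}\big[D^2e_1-e_0-\tfrac12(D\log m)De_1\big]-\Phi\big(D\log\tfrac\alpha\beta\big)s_r,\qquad s_{rr}=-\tfrac12\Phi^{-2}e_1 .$$
Apply $\partial_r^{j-1}$ and use (5) again:
$$2D(\Phi\,\partial_r^jd)=\Phi^{-1}\Big[D^{j+1}e_j-\tfrac12(D\log m)D^je_j-D^{j-1}e_{j-1}+\tfrac12\big(D\log\tfrac\alpha\beta\big)D^{j-2}e_{j-1}\Big].$$

Integrate at $r=0$ against $dv/(2\alpha^2)$, and integrate by parts. By (6), the terms containing $e_j$ are $O(\lambda^{-2j-2})$. Moreover
$$D\Phi^{-1}+\tfrac12\Phi^{-1}D\log\tfrac\alpha\beta=-\Phi^{-1}D\log\beta .$$
At the end of the interval we therefore have
$$2\Phi\,\partial_r^jd=(-1)^{j+1}\int Q\,e_{j-1}\frac{dv}{2\alpha^2}+O(\lambda^{-2j-2}).$$
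There $\mathsf A=0$, $\partial_r^js=0$ and $\alpha=\beta=\Phi$. The coefficient sought is thus $\Phi^2\partial_r^jd\,\big((dx^1)^2-(dx^2)^2\big)$. Together with (6), this proves (3). ∎

## 5. Exact gluing

Fix $s\ge2k+2$. Let $X^s$ be the space of states with a fixed $c$ whose components of weight $w$ lie in $H^{s-w}(S^2)$. We use $\Phi,\Phi'$ as the coordinates of weight zero.

Let $z_1$ be a smooth state with conformal metric $c_1$. Consider controls
$$\kappa=0,\qquad c=c_1\exp(H+U),\qquad U=\sum_{i=1}^n\varphi_i(v)U_i(x).$$
Here $H$ and $U_i$ are symmetric tracefree endomorphisms, and $U_i\in H^s$. Both $H$ and the $\varphi_i$ are smooth and vanish near the ends of the interval.

Let $\mathcal E(z,U)$ be the final state of the arc starting at $z$. By the weight structure of (1) and (2), and because $H^{s-2k}$ is an algebra, $\mathcal E$ is a smooth map into $X^s$. Solving backwards shows that $D_z\mathcal E$ is invertible.

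**Proposition 8.** One can choose the interval, $H$, the $\varphi_i$ and a smooth state $z_*$ so that:

* $\mathcal E(z_*,0)=z_1$;
* the first-order state along this arc is arbitrarily close to that of $z_1$;
* $D_U\mathcal E(z_*,0)$ has closed range of finite codimension.

*Proof.* **The background.** Choose two smooth symmetric tracefree endomorphism fields with no common zero. Choose four disjoint translates of an interval in $(0,1)$, and on each the corresponding translate of a nonzero bump function $F$. Let $H_0$ be $F$ times the first field on two of the intervals, and $F$ times the second field on the other two.

On $[0,\ell]$ put $H=\eta H_0(v/\ell)$ with $\eta=\ell^{2/3}$. Define $z_*$ by solving backwards from $z_1$. Since $\int|H'|^2dv=O(\ell^{1/3})$, with all angular derivatives, the first-order state tends to that of $z_1$ as $\ell\to0$.

**The symbol.** The map $D_U\mathcal E$ is a differential operator on $S^2$, whose component of weight $w$ has order at most $w$. It suffices to show that its weighted principal symbol is surjective at every $(x,\xi)$ with $|\xi|=1$. Indeed, composing with powers of $1-\Delta$ then gives an operator $\mathcal D$ of order zero for which $\mathcal D\mathcal D^*$ is elliptic.

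The symbol is the endpoint map of the equations linearized about the plane wave $\gamma(v,x)$, with $x$ frozen and $\partial_A=i\xi_A$. Rescale $v$ to $[0,1]$ by a boost, which does not affect surjectivity. In suitable linear coordinates the background is then $\exp(\eta H_0)$, up to $O(\ell+\eta^2)$ in $C^1$, and $\xi=dx^1$. So on each fixed control the symbol is
$$\mathsf M_0+\eta\mathsf M_1+O(\ell+\eta^2),\qquad \ell+\eta^2=o(\eta).\tag{7}$$

**The flat map $\mathsf M_0$.** Write the perturbation of $\gamma$ as $\sigma I+U$, and put
$$P=h-\operatorname{div}U+\nabla\sigma,\qquad Z=\gamma^{(1)}_{11}-3\gamma^{(1)}_{22}.$$
Linearizing (1) about flat space gives
$$\sigma''=0,\quad P'=0,\quad Z'=iP_1,\quad(\gamma^{(1)}_{22})'=\tfrac12(\sigma+U_{22}),\quad(\gamma^{(1)}_{12})'=\tfrac12(iP_2-U_{12}).$$

For $j\ge1$, the linearization of $R_{rA}=0$ gives $\partial_r^{j+1}b=\nabla\operatorname{tr}\gamma^{(j)}-\operatorname{div}\gamma^{(j)}$. The linearization of $R_{AB}=0$ then gives
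$$(\gamma^{(j+1)})'=-\tfrac12\Delta\gamma^{(j)}+\tfrac12\nabla^2\operatorname{tr}\gamma^{(j)}.$$
For the $12$ and $22$ components this is $(\gamma^{(j+1)})'=\tfrac12\gamma^{(j)}$.

As coordinates on final states use the $2k$ numbers $\gamma^{(j)}_{12},\gamma^{(j)}_{22}$, and the five *charges* $\sigma,\sigma',P_1,P_2,Z$. The first $k$ moments of $U$ prescribe the $2k$ numbers freely, while the charges stay zero. It remains to show that $\mathsf M_1$, restricted to $\ker\mathsf M_0$, prescribes the five charges freely.

**The map $\mathsf M_1$.** Take one of the four intervals on which $H=\eta F\mathsf e$ with $\mathsf e(x)\ne0$. Let $U=u_1\mathsf e+u_2\mathsf e^\perp$ be supported there, where $\mathsf e^\perp\neq0$ is symmetric, tracefree and orthogonal to $\mathsf e$. Assume that the first $k$ moments of $u_1,u_2$ vanish. Then the flat solution vanishes outside this interval.

With $X=H+U$, the endomorphism $\chi$ is $\frac12\theta I+\frac12X'-\frac14[X,X']+O(X^3)$. To first order in $\eta$, (1) gives
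$$\sigma''=-\tfrac12\operatorname{tr}(H'U'),\qquad P_A'=-\tfrac12\partial_B\big([H,U']+[U,H']\big)^B_A-\tfrac12\partial_A\operatorname{tr}(H'U).$$
Hence the changes of $\sigma',P_1,P_2$ across the interval are nonzero multiples of
$$\eta\int F''u_1,\qquad\eta\int F'u_1,\qquad\eta\int F'u_2 .$$
The functions $F',F'',1,v,\dots,v^{k-1}$ are linearly independent, because $F\neq0$ has compact support. So these three changes are arbitrary.

Now use $U$ on the first interval carrying $\mathsf e$, and the translate of $-U$ on the second. Let $\tau\ne0$ be the translation distance. By translation invariance and $Z'=iP_1$, the final values of $\sigma'$ and $P$ cancel, while $(\sigma,Z)=\tau(\Delta\sigma',i\Delta P_1)$. Here $\Delta$ denotes the change across the first interval. Thus all five charges are attained.

By (7), the symbol is surjective at $(x,\xi)$ for small $\ell$, and finitely many controls suffice. The same controls work at nearby $(x,\xi)$. Compactness of the unit cosphere bundle gives the $\varphi_i$ and a uniform $\ell$. ∎

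**Proof of Theorem 1.** Follow the given outgoing null hypersurface for a short time forwards from $S_0$. Reparametrize its $c(v)$ so that it is unchanged near $S_0$ and becomes constant, and solve the vacuum equations. Do the same backwards from $S_1$. This gives states $z_0,z_1$, arbitrarily close to those of $S_0,S_1$. It suffices to join them by a resting arc.

Apply Proposition 8 to $z_1$. Choose a finite-dimensional space $\mathcal Z$ of smooth variations of the state such that $D_z\mathcal E(\mathcal Z)$ complements the range of $D_U\mathcal E$. Let $\mathcal U$ be the orthogonal complement of $\ker D_U\mathcal E$.

By the implicit function theorem, for $z$ near $z_*$ in $X^s$ the equation
$$\mathcal E(z-\pi,U)=z_1$$
has a unique small solution $(\pi(z),U(z))\in\mathcal Z\times\mathcal U$, continuous in $z$. Uniqueness gives $\pi(z_*+t)=t$ for $t$ in a small closed ball $B\subset\mathcal Z$.

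By (O), a family of strict subsolutions joins the first-order states of $z_0$ and $z_*+t$, for $t\in B$. Apply Proposition 6, and then Proposition 7 for $j=2,\dots,k$ in turn. We obtain a family of resting arcs from $z_0$ to states $\hat z(t)$, arbitrarily close to $z_*+t$ in $X^s$.

The continuous map $t\mapsto t-\pi(\hat z(t))$ then sends $B$ into itself. By Brouwer's theorem, $\pi(\hat z(t))=0$ for some $t$. For this $t$, the control $U(\hat z(t))$ takes $\hat z(t)$ exactly to $z_1$. Each step preserves $y>0$. ∎

## 6. Subsolutions ending on a Kerr horizon

### 6.1 Two general lemmas

**Lemma 9 (jumps).** Consider a finite chain of strict subsolutions. At each junction, and at the two ends, allow a jump in which $\gamma,h$ are unchanged and $\theta,Y$ do not increase. Then the end states are joined by a strict subsolution. If $y>0$ on the whole chain, this can be preserved.

*Proof.* At each jump insert an interval of length $\ell$, with $c$ constant, $\kappa=0$ and
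$$T=\ell^{-1}\big((\theta^--\theta^+)dv^2+2(Y^--Y^+)\big)+dv^2+\gamma^->0.$$
As $\ell\to0$, the solution of $\mathcal R=T$ on this interval approaches the linear interpolation of the jump. Smooth $(c,\kappa,T)$ near the junctions, keeping $T>0$.

Solve $\mathcal R=T$ forwards from the initial state and backwards from the final state. By (C), both solutions converge to the original one on a fixed subinterval of a smooth piece. By the equations, the convergence there is in $C^\infty$. Join the two solutions on that subinterval with a cutoff. ∎

Note that (1), and in particular $E$, is unchanged under $\gamma\mapsto C\gamma$ for constant $C$, with $h,Y,\kappa$ fixed.

**Lemma 10 (slow deformation).** Let $(\gamma_\tau,h_\tau)$, $0\le\tau\le1$, be a smooth path, and let $A$ exceed the area of $\gamma_0$. Any state $(\gamma_0,\theta_0,h_0,Y_0)$ with $\theta_0>0$ is joined by a strict subsolution to a state of area $A$, with $\theta>0$ and with $(\gamma,h)$ isometric to $(C\gamma_1,h_1)$.

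If $E>0$ along the path, the final $Y$ can be taken positive definite. If moreover $Y_0>0$, one can keep $y>0$.

*Proof.* Rescale the metrics and apply Moser's theorem [Mo], so that the area form increases strictly and pointwise in $\tau$, up to total area $A$. Thus $\zeta=\frac12\operatorname{tr}\partial_\tau\gamma>0$.

Choose a constant $c_*$ with $E>2c_*\gamma$ along the path, and take $c_*>0$ if $E>0$. For $V\ge1$ and $V\le v\le Ve^{1/\delta}$, set
$$\tau=\delta\log(v/V),\qquad\kappa=0,\qquad Y=Y_0+c_*(v-V)\gamma_\tau .$$
Uniformly in $V$,
$$v^2\mathcal R_{vv}=\delta\zeta+O(\delta^2),\qquad v\mathcal R_{vA}=O(\delta),\qquad\mathcal R_{AB}=E-2c_*\gamma+O(\delta).$$
This form is positive definite for small $\delta$.

Now take $V$ large. The initial expansion $\delta\zeta/V$ is then less than $\theta_0$, so Lemma 9 applies. If $c_*>0$, the final $Y$ is positive definite. ∎

### 6.2 The horizon geometry

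Assume $a\ge0$, and scale so that $r_+^2+a^2=1$. Put $x=\cos\vartheta$ and
$$\beta=\frac{a^2}{r_+^2}\in[0,1],\qquad\Gamma=1+\beta x^2,\qquad P=\frac{(1+\beta)(1-x^2)}\Gamma,\qquad\varpi=\frac P\Gamma\,d\phi .$$

Let $L$ be the Killing generator. On the horizon, $dL^\flat=L^\flat\wedge(h-2\kappa\,dv)$. In ingoing Kerr coordinates this gives, on a coordinate sphere,
$$\gamma_\beta=\frac{dx^2}P+P\,d\phi^2,\qquad h=w\,\varpi-d\log\Gamma,\qquad w=w_\beta:=\sqrt\beta\Big(2+\frac{1-\beta}{1+\beta}\Gamma\Big).\tag{8}$$

Now allow any function $w(x)$ in (8). Since $\Gamma\varpi$ is a Killing form,
$$E=\operatorname{Ric}(\gamma_\beta)-2\Gamma^{-1/2}\nabla^2\Gamma^{1/2}+\operatorname{sym}(dw\otimes\varpi)-\tfrac12w^2\varpi^2 .$$
The Gauss curvature is $(1+\beta)^2(1-3\beta x^2)\Gamma^{-3}$. Substituting it, we get
$$E=\frac{1-\beta^2}{\Gamma^2}\gamma_\beta+\tfrac12(4\beta-w^2)\varpi^2+\operatorname{sym}(dw\otimes\varpi).\tag{9}$$

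For $w=w_\beta$, in the orthonormal frame along $x$ and $\phi$, this is
$$E=\frac{1-\beta}{\Gamma^2}\begin{pmatrix}1+\beta&\beta^{3/2}x(1-x^2)\\ \beta^{3/2}x(1-x^2)&1+\beta-\beta(1-x^2)\big(2+\frac{1-\beta}{2(1+\beta)}\Gamma\big)\end{pmatrix}.$$
Since $\Gamma\le1+\beta$, the lower right entry of the matrix is at least $2\beta x^2+\frac12(1-\beta)$. The square of the off-diagonal entry is at most $\beta^3x^2$. Therefore
$$E>0\quad\text{on every subextremal Kerr horizon.}\tag{10}$$

By stationarity, (1) gives $E=2\kappa Y$, where $\kappa=\frac12r_+(1-\beta)$. So $Y>0$ for $\beta<1$. Letting $\beta\to1$ shows that $y>0$ also in the extremal case.

### 6.3 Reaching the horizon

**Proposition 11.** Let $S_0$ have $\theta>0$ and $|S_0|<A(M,a)$. After a constant boost, its state is joined by a strict subsolution to a state with $\theta>0$, $Y>0$, and the horizon geometry $(\gamma,h)$ of Kerr$(M,a)$. For the initial spheres listed at the end of Theorem 2, one can keep $y>0$.

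*Proof.* **Subextremal targets.** By Lemma 10, first reach a round metric with $h=0$ and area still less than $A(M,a)$. Then apply Lemma 10 to the path (8), from $\beta=0$ to the target value. This path has $E>0$ by (10).

The listed initial spheres have $Y>0$. By (10) and openness, they are connected to the round sphere through pairs with $E>0$. So $y>0$ can be kept throughout.

**Extremal targets.** We construct a last stage explicitly. A star denotes values at $\beta=1$. For $1\le v\le V$ put
$$\mu=\varepsilon\Big(\frac1v-\frac1V\Big),\qquad\beta=1-\eta\mu,\qquad\gamma=\big(1-\tfrac\mu2\big)\gamma_\beta,\qquad w=2-\mu,\qquad\kappa=\frac{\varepsilon}{4v^2}\log\Gamma_*,$$
with $h=w\varpi-d\log\Gamma$. At $v=V$ this is the extremal geometry. We choose $\eta$ first, then $V$, then $\varepsilon$.

By (9),
$$E=\mu E_1+O(\mu^2),\qquad E_1=2\eta\,\Gamma_*^{-2}\gamma_*+(2-2\eta)\varpi_*^2 .$$
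Define
$$2Y=\varepsilon\Big(\frac\eta8(\log v)\,\gamma_*-\frac{v-1}VE_1\Big).$$

We have $\theta=\varepsilon/(2v^2)+O(\varepsilon^2)$. In $\mathcal R_{vA}$, the term $\nabla\kappa$ cancels the exact part of $\frac12\theta h$. Up to $O(\varepsilon^2)$, (1) therefore gives
$$\mathcal R_{vv}=\frac\varepsilon{v^3},\qquad\mathcal R_{vA}=\frac\varepsilon{v^2}J_A,\qquad\mathcal R_{AB}=\frac\varepsilon v\Big(E_1-\frac\eta8\gamma_*\Big),\qquad J=-\varpi_*+O(\eta).$$

Now $J\otimes J\le\frac32\varpi_*^2+C\eta^2\gamma_*$ and $\Gamma_*\le2$. So for small $\eta$,
$$E_1-\tfrac\eta8\gamma_*-J\otimes J\ge\tfrac\eta8\gamma_* .$$
By the Schur complement criterion, the leading part of $\mathcal R$ is positive definite.

Choose $V$ with $\frac\eta8(\log V)\gamma_*>E_1$. By concavity of the logarithm, $Y>0$ on $(1,V]$. Then choose $\varepsilon$ small, so that $\mathcal R>0$ everywhere and $E>0$ at $v=1$. Rescale $\gamma$ to have final area $A(M,a)$. For small $\varepsilon$, the initial area of this stage exceeds $|S_0|$.

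It remains to reach the start of this stage. For fixed $\gamma$, the tensor $E$ is concave in $h$. So the segment joining the $h$ at $v=1$ to the Kerr form with the same $\beta<1$ has $E>0$. As in the subextremal case, Lemma 10 reaches this $(\gamma,h)$ with $\theta>0$ and $Y>0$.

Boost the earlier part by a constant so that its final $\theta$ exceeds the value at $v=1$. Since $Y(1)=0$, Lemma 9 applies. To keep $y>0$, first add a sufficiently small positive multiple of $\gamma_*$ to $Y$ in the last stage. ∎

**Proof of Theorem 2.** Every cut of the horizon has $\theta=0$, and has the geometry (8) up to an exact term in $h$. Remove that term by a boost. A further constant boost makes its $Y$ smaller than the final $Y$ in Proposition 11. Now apply Lemma 9 and Theorem 1.

Conversely, along a gluing we have $\theta'\le\kappa\theta$, and $\theta=0$ at $S_1$. Hence $\theta\ge0$ everywhere. Since $\theta>0$ at $S_0$, the area increases strictly. ∎

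## 7. Proof of Theorem 3

**Lemma 12.** Let $R>r_-$ with $R\ne r_+$. The outgoing null hypersurface through the Kerr coordinate sphere of radius $R$ extends smoothly to the past as far as a cut of a horizon $\{r=r_+\}$, which it crosses transversally.

*Proof.* The case $a=0$ is clear, so let $a>0$. The generator starting at polar angle $\vartheta_0$ has zero angular momentum, nonzero energy, and initially $\dot\vartheta=0$. Let $\Delta=r^2-2Mr+a^2$. In a suitable parameter $\sigma\ge0$, Carter's equations [Ca] read
$$a^2r_\sigma^2=\mathcal P:=(r^2+a^2)^2-a^2\Delta\sin^2\vartheta_0,\qquad\vartheta_{\sigma\sigma}=-\sin\vartheta\cos\vartheta .$$

Since $\mathcal P>0$, the radius moves monotonically to $r_+$ and arrives with $r_\sigma\ne0$. The poles and the equator are fixed. By axisymmetry, it suffices to prove that
$$\frac{\partial\vartheta}{\partial\vartheta_0}\Big|_r=\frac{\partial\vartheta}{\partial\vartheta_0}\Big|_\sigma+\vartheta_\sigma\frac{\partial\sigma}{\partial\vartheta_0}>0,\tag{11}$$
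where
$$\sigma=a\int\mathcal P^{-1/2}|dr|,\qquad\frac{\partial\sigma}{\partial\vartheta_0}=a^3\sin\vartheta_0\cos\vartheta_0\int\Delta\,\mathcal P^{-3/2}|dr| .$$
By Sturm comparison, the first term in (11) is at least $\cos\sigma$ for $\sigma\le\pi/2$.

In the exterior, $r\ge a$, $\Delta\le r^2+a^2$ and $\mathcal P\ge r^2(r^2+a^2)$. Hence $\sigma\le1$, $|\vartheta_\sigma|\le\frac12$ and $|\partial\sigma/\partial\vartheta_0|\le\frac16$. Since $\cos1>\frac1{12}$, (11) holds.

In the interior, $\Delta\le0$, so $\sigma\le\int a\,(r^2+a^2)^{-1}dr<\pi/2$. Both $\vartheta_\sigma$ and $\partial\sigma/\partial\vartheta_0$ have the sign of $-\cos\vartheta_0$. The second term in (11) is therefore nonnegative. ∎

**Case 1: $4\pi R_i^2<A(M_f,a_f)$.** If $R_f=r_+$, apply Theorem 2. Otherwise let $S'$ be the cut given by Lemma 12. Its ingoing null normal generates a Killing horizon, so $Y=0$ on $S'$.

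Exchanging the two null normals reverses $h$ up to an exact form. The reflection $\phi\mapsto-\phi$ does the same. So, after a boost, $S'$ has the geometry (8).

A constant boost makes its $\theta$ as small as we like and leaves $Y=0$. Proposition 11, Lemma 9 and Theorem 1 then glue the Schwarzschild sphere to $S'$. Append the Kerr null hypersurface from $S'$ to the target.

**Case 2: $4\pi R_i^2\ge A(M_f,a_f)$.** Then $R_i\ge M_f$. Scale so that $R_f=1$, and put $m=M_f\le1/C$. Follow the Schwarzschild cone out to radius $\frac12$.

For $\frac12\le R\le1$, let $M(R)$ be linear from $M_i$ to $m$, so that $dM/dR\ge m$. With $\mathring\gamma$ the unit round metric, set
$$R'=e^{-mR},\qquad\gamma=R^2\mathring\gamma,\qquad h=0,\qquad\kappa=0,\qquad Y=\frac{R-2M(R)}{2R'}\,\mathring\gamma .$$
The end states are those of Schwarzschild spheres of masses $M_i$ and $m$. For small $m$, (1) gives
$$\mathcal R_{vv}=\frac{2mR'^2}R\ge m,\qquad\mathcal R_{vA}=0,\qquad\mathcal R_{AB}=\Big(2\frac{dM}{dR}-m(R-2M)\Big)\mathring\gamma\ge m\mathring\gamma .$$

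Since $|a_f|\le m$, the Kerr metric in Boyer–Lindquist coordinates differs from Schwarzschild by $O(m^2)$ near $r=1$, with all derivatives. So an $O(m^2)$ perturbation as in (O) makes the subsolution end at the Kerr state. It remains strict if $C$ is large. Theorem 1 completes the proof. ∎

## 8. Proof of Corollary 4

The passage from gluing to spacetimes is the argument of Kehle and Unger [KU1, §5], [KU2, §4], which we recall. It uses Cauchy stability and Luk's theorem [Lu]: vacuum data on two compact null hypersurfaces meeting in a sphere have a development in a one-sided neighbourhood of their whole union. Each step loses finitely many derivatives, so we take $k$ and $s$ large.

Call a sphere *filled* if it bounds a compact ball $B$ in a Cauchy surface and the past domain of dependence $D^-(B)$ is compact. This property persists when $B$ is slightly enlarged. Round spheres in Minkowski space are filled.

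**The inductive step.** Let $S_0=\partial B_0$ be filled, with smooth metric nearby, $\theta>0$ and $|S_0|<A(M,a)$. By Theorem 2, glue it to the Kerr horizon. Continue $\mathcal N$ along a slab of that horizon to a coordinate sphere $S_1$.

Solve to the future of $\mathcal N$, using the future ingoing null hypersurface of $S_0$. Solve to the past of $\mathcal N$, using the past ingoing null hypersurface of $S_1$ in Kerr. By uniqueness for (2), the two solutions have the same $k$-jet on $\mathcal N$. By domain of dependence, they continue the old interior and the Kerr exterior, respectively.

Choose a spacelike hypersurface $\Sigma'$ that runs just to the future of $B_0$ and $\mathcal N$, crosses $\mathcal N$ at $S_1$, and continues through Kerr coordinate spheres to spatial infinity. Along $\mathcal N$ one can use the graph $r=\varepsilon(1-e^{C(v_1-v)})$, with $C$ large and $\varepsilon$ small. Let $B_1\subset\Sigma'$ be the ball bounded by $S_1$. The maximal development of $\Sigma'$ contains a neighbourhood of $B_0\cup\mathcal N$.

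On a slight enlargement of $B_0$, the new Cauchy data differ from the old only outside $B_0$, and the difference vanishes to high order at $S_0$. Cutting off the difference in a thin collar makes it small in a high Sobolev norm. Cauchy stability for the reduced equations, together with domain of dependence, shows that the new development contains a neighbourhood of the compact set $D^-(B_0)$.

The set $D^-(B_1)$ is the union of $D^-(B_0)$ and the region between $B_0\cup\mathcal N$ and $B_1$. So $S_1$ is filled. A coordinate sphere of $\Sigma'$ slightly outside $S_1$ is then filled as well. It has $\theta>0$ and area close to $A(M,a)$. The past domain of dependence of its ball contains the horizon slab with a collar.

**Conclusion.** Start from a small Minkowski sphere and perform this step for $j=1,\dots,n$. In the last development, deform $\Sigma'$ to the past within a compact set, to obtain a Cauchy surface $\Sigma$ disjoint from the compact set $D^-(B_1)$.

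Every point of $\Sigma$ lies in the causal past of $\Sigma'\setminus B_1$, and hence of $\mathscr I^+$. The future development of $\Sigma'\setminus B_1$ is the exterior of Kerr$(M_n,a_n)$ to the future of that slice. Its boundary, the Kerr horizon to the future of $S_1$, is the event horizon. ∎
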